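\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage[colorlinks=true,citecolor=teal,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\trg}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dsig}{\,\mathrm{d}\sigma}

\title[Shrinking Ricci solitons with focal sets of codimension two]{Rigidity of shrinking Ricci solitons with focal sets of codimension two}
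\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
We show that a complete $n$-dimensional gradient shrinking Ricci soliton whose scalar curvature is $n-2$ times the soliton constant is a finite quotient of the product of an Einstein manifold and the Gaussian plane. No further hypothesis is made on the curvature or on the dimension. This settles the last open case, in dimension six, of Cao's conjecture that shrinking solitons with constant scalar curvature are rigid. The proof rests on a monotonicity formula for the Dirichlet energy on the level hypersurfaces of the potential function, applied to their first eigenfunctions. It gives, more generally, a splitting theorem under a lower bound for the Bakry--\'Emery Ricci tensor, and we show by examples that this splitting theorem fails in every higher codimension.
\end{abstract}

\maketitle

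\section{Introduction and main results}\label{sec_intro}

Let $(M^n,g)$ be a connected Riemannian manifold, $f$ a smooth function on $M$ and $\lambda$ a positive constant. One calls $(M^n,g,f,\lambda)$ a gradient shrinking Ricci soliton when
\begin{align}\label{eq_soliton}
	\Ric+\nabla^2f=\lambda g.
\end{align}
The simplest examples are the products $\widetilde N^k\times\R^{n-k}$, where $\Ric_{\widetilde N}=\lambda g_{\widetilde N}$ and $f=\frac\lambda2|x|^2$ on the second factor, and their quotients by finite groups acting freely on $\widetilde N$ and orthogonally on $\R^{n-k}$. Petersen and Wylie \cite{pewy} named these solitons rigid, and showed that they are exactly the complete ones for which the scalar curvature $R$ is constant and all the planes containing $\nabla f$ have zero sectional curvature. According to a conjecture of Cao, recorded in \cite{chengzhou}, the second condition is superfluous: a complete gradient shrinking Ricci soliton with constant scalar curvature should be rigid.

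For such a soliton, Fern\'andez-L\'opez and Garc\'ia-R\'io \cite[Theorems 1 and 10]{fr16} showed that $R=k\lambda$ for an integer $0\leq k\leq n$, that $k\neq1$, and that the soliton is rigid if $k=n-1$. It is Gaussian if $k=0$ and Einstein if $k=n$ \cite[Propositions 3.1 and 3.3]{pewy}. Cheng and Zhou \cite{chengzhou} established the conjecture in dimension four. The K\"ahler case is known in all dimensions \cite{horkahler,hlowz,lowz}. In the general case, Li, Li, Ou, Qu, Wu and Zhou \cite[Corollary 1.1]{lloqwz} recently proved rigidity when the minimum set of $f$ is totally geodesic, and Hor\'acio \cite[Theorem 1.1]{horfocal} proved that this set is totally geodesic when $k=2$ or $k=3$. Thus the conjecture holds for $R\leq3\lambda$ \cite[Corollary 1.3]{horfocal}, and in dimension five \cite[Theorem 1.2]{horfocal}. In dimension six, the value $R=4\lambda$ remained open.

Put $q=n-k$. When $R=k\lambda$ with $k<n$, the standard identities $R+\Delta f=n\lambda$ and $R+|\nabla f|^2-2\lambda f=\mathrm{const}$ allow us to normalize $f$ so that
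\begin{align}\label{eq_iso}
	|\nabla f|^2=2\lambda f,\qquad \Delta f=q\lambda.
\end{align}
The minimum set $N=f^{-1}(0)$, also called the focal set of $f$, is then a compact submanifold of codimension $q$ \cite{chengzhou,fr16}. Our main result treats the case $q=2$ in all dimensions.

\begin{theorem}\label{thm_main}
Let $(M^n,g,f,\lambda)$ be a complete gradient shrinking Ricci soliton with constant scalar curvature $R=(n-2)\lambda$. Then $M$ is rigid. That is, it is a finite quotient of $\widetilde N^{n-2}\times\R^2$, where $\widetilde N$ is compact and simply connected, $\Ric_{\widetilde N}=\lambda g_{\widetilde N}$, and $f=\frac\lambda2|x|^2$ on $\R^2$ up to a constant.
\end{theorem}

For $n=4$ this is the theorem of \cite{chengzhou}, and for $n=5$ it is contained in \cite{loqw} and \cite[Theorem 7.1]{horfocal}. In those dimensions the Einstein factor is a round sphere. For $n\geq6$, it can have nonzero Weyl tensor, and rigidity was known only under extra assumptions. Li, Qu and Wu \cite[Theorem 1.1]{lqw} assume smooth convergence to $\Sph^{n-2}\times\R^2$ at infinity, together with an inequality for $\nabla_{\nabla f}\Ric$ outside a compact set; see also \cite{wangwu}. For $n=6$, \cite[Theorems 1.4 and 1.5]{horfocal} assume integral inequalities for the Weyl tensor of $N$. Our proof uses none of these results. Since $4=6-2$, it completes the classification in dimension six.

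\begin{theorem}\label{thm_six}
The conjecture of Cao is true in dimension six. A complete six-dimensional gradient shrinking Ricci soliton with constant scalar curvature is a finite quotient of one of
\[
	\R^6,\quad \Sph^2\big(1/\sqrt\lambda\big)\times\R^4,\quad \Sph^3\big(\sqrt{2/\lambda}\big)\times\R^3,\quad \widetilde N^4\times\R^2,\quad \widetilde N^5\times\R,\quad \widetilde N^6,
\]
where $\Sph^k(\rho)$ denotes the sphere of radius $\rho$, and $\widetilde N^k$ is a compact simply connected Einstein manifold with Einstein constant $\lambda$.
\end{theorem}

\begin{corollary}\label{cor_range}
A complete $n$-dimensional gradient shrinking Ricci soliton with constant scalar curvature is rigid if $R\leq3\lambda$ or $R\geq(n-2)\lambda$. In particular, it is rigid if $n\leq6$.
\end{corollary}

The preprints \cite{horfocal,lloqwz} enter the proofs of Theorem \ref{thm_six} and Corollary \ref{cor_range} only for the values $R=2\lambda$ and $R=3\lambda$. We do not prove the full conjecture. It remains open for $4\leq k\leq n-3$, and the first of these cases is $n=7$, $R=4\lambda$.

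\subsection*{Further results}

Once \eqref{eq_iso} is known, the proof of Theorem \ref{thm_main} needs only half of the soliton equation, namely
\begin{align}\label{eq_super}
	\Ric+\nabla^2f\geq\lambda g.
\end{align}
Theorem \ref{thm_main} is therefore a special case of the following splitting theorem.

\begin{theorem}\label{thm_split}
Let $(M^n,g)$ be a complete connected Riemannian manifold, let $\lambda>0$, and let $f$ be a smooth function satisfying \eqref{eq_super} and \eqref{eq_iso} with $q=2$. Then $\nabla^2f$ is parallel, and the universal cover of $M$ is isometric to $\widetilde N^{n-2}\times\R^2$, where $\widetilde N$ is compact, $\Ric_{\widetilde N}\geq\lambda g_{\widetilde N}$, and $f=\frac\lambda2|x|^2$ on $\R^2$. The deck group is finite, and it acts freely on $\widetilde N$ and orthogonally on $\R^2$.
\end{theorem}

In this generality, the restriction on $q$ is optimal.

\begin{theorem}\label{thm_examples}
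For all integers $q\geq3$ and $k\geq2$ and every $\lambda>0$, there are a complete metric $g$ with $\Ric\geq0$ on $\R^q\times\Sph^k$ and a smooth function $f$ which satisfy \eqref{eq_iso} and \eqref{eq_super}, and for which $\nabla^2f$ is not parallel.
\end{theorem}

These examples are not solitons. They show that the remaining cases of the conjecture cannot be deduced from \eqref{eq_iso} and \eqref{eq_super} alone.

\subsection*{Strategy of proof}

Let $r=\sqrt{2f/\lambda}$ and $s=\log r$. The gradient flow of $f$ identifies the level sets $\Sigma_r$ with a fixed closed manifold $\Sigma$. Dividing their metrics by $r^2$, we get a family of metrics $h_s$ on $\Sigma$, all with the same normalized volume measure. On $\widetilde N\times\R^2$, the manifold $(\Sigma,h_s)$ is the product of a unit circle and a shrinking copy of $\widetilde N$. Our aim is to find this circle on a general $M$, and we detect it through the first positive eigenvalue $\nu(s)$ of $h_s$.

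There are two ingredients. The first is that $\nu$ is bounded above (Proposition \ref{prop_bounded}), because the flow separates distant points at an exponential rate. The second is an identity for the Dirichlet energy $E(s)$ of a fixed function $\varphi$ on $\Sigma$ (Theorem \ref{thm_identity}). When $q=2$ and $\varphi$ has unit $L^2$ norm, it shows that $\dot E\geq0$ and
\[
	\frac{\dd}{\dd s}\Big(\dot E+\|\Delta\varphi+E\varphi\|_{L^2}^2\Big)\geq(\lambda r^2-2E)\dot E.
\]
The only curvature of the level sets that appears in the computation is their Ricci tensor, and it is removed by the Bochner formula. This is why the Weyl tensor, which is the obstacle in \cite{horfocal,lqw}, plays no role. Since $\nu$ is nondecreasing and bounded, its derivative tends to zero along a sequence $s_j\to\infty$. We take for $\varphi$ a first eigenfunction of $h_{s_j}$ and integrate the inequality backward from $s_j$. In the limit we obtain a common eigenfunction of all the metrics $h_s$, whose gradient spans a parallel line field (Proposition \ref{prop_eigenfunction}). The splitting follows.

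The description of the level sets through the rescaled shape operator is taken from \cite[Sections 6 and 7]{horfocal}; see also \cite{lloqwz,lqw}. The nonnegativity of $\Ric$ on solitons with $q=2$ goes back to \cite{fr16}. The idea of playing the coefficient $\lambda r^2$ against a bound at infinity appears in \cite[Section 7]{horfocal}, where it is applied to a cubic curvature quantity on four-dimensional level sets. Our distance estimate is the soliton form of an argument of Hamilton \cite[Section 17]{hamilton} and Perelman \cite[Lemma 8.3]{perelman}, and the use of the Bochner formula on an eigenfunction is modeled on the classical argument of Lichnerowicz and Obata \cite{obata}.

Section \ref{sec_prelim} collects the distance estimate and the equations of the level sets. Sections \ref{sec_eigenvalue} and \ref{sec_bochner} provide the two ingredients above, for every $q\geq2$. Theorems \ref{thm_main}, \ref{thm_six} and \ref{thm_split} and Corollary \ref{cor_range} are proved in Section \ref{sec_two}, and Theorem \ref{thm_examples} in Section \ref{sec_higher}.

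\section{Preliminaries}\label{sec_prelim}

We identify symmetric bilinear forms with self-adjoint endomorphisms, and $|\cdot|$ denotes the Hilbert--Schmidt norm on them. The Laplacian is $\Delta=\divg\nabla$. In Sections \ref{sec_prelim} to \ref{sec_bochner}, $(M^n,g)$ is complete and connected, and $f$ satisfies \eqref{eq_iso} and \eqref{eq_super} for some $\lambda>0$ and some integer $q\geq2$. We write
\[
	r=\sqrt{2f/\lambda},\qquad X=\frac1\lambda\nabla f,\qquad P=\nabla X=\frac1\lambda\nabla^2f,\qquad T=\Ric+\nabla^2f-\lambda g.
\]
Thus $T\geq0$, and $T=0$ on a soliton. The set $N=f^{-1}(0)$ has empty interior, because $\Delta f>0$; we need nothing else about it. On $M\setminus N$, we have $|\nabla r|=1$ and $X=r\nabla r$.

Differentiating the first equation in \eqref{eq_iso} gives $PX=X$, so that $T(X,\cdot)=\Ric(X,\cdot)$. By the Bochner formula and \eqref{eq_iso},
\[
	q\lambda^2=\frac12\Delta|\nabla f|^2=|\nabla^2f|^2+\Ric(\nabla f,\nabla f).
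\]
Hence
\begin{align}\label{eq_P}
	\trg P=q,\qquad |P|^2+T(X,X)=q.
\end{align}
Since $T\geq0$, it follows that
\begin{align}\label{eq_bounds}
	|P|\leq\sqrt q,\qquad \Ric\geq\lambda(\Id-P)\geq\lambda(1-\sqrt q)\Id.
\end{align}
We have $|X|=r$ and $Xf=2f$. Thus the speed of an integral curve of $X$ is bounded on bounded time intervals, the flow $\phi_s$ of $X$ is defined for all $s\in\R$, and $r\circ\phi_s=e^sr$. Let $d$ be the distance function of $M$.

\begin{lemma}\label{lem_distance}
Let $D=2(n-1)/\lambda+2(1+\sqrt q)$. For all $x,y\in M$ and $s\geq0$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $d(x,y)\leq r(x)+r(y)+D$; in particular, $f$ is proper;
\item $d(\phi_s(x),\phi_s(y))-D\geq e^s\big(d(x,y)-D\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma\colon[0,L]\to M$ be a minimizing unit speed geodesic. We claim that
\begin{align}\label{eq_geodesic}
	\int_0^L\inner{P\gamma'}{\gamma'}\dd t\geq L-D.
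\end{align}
Put $w=1-\inner{P\gamma'}{\gamma'}$. By \eqref{eq_bounds}, $w\leq1+\sqrt q$ and $\lambda w\leq\Ric(\gamma',\gamma')$. If $L\leq2$, the first inequality gives $\int_0^Lw\,\dd t\leq D$. If $L>2$, let $\eta(t)=\min\{t,1,L-t\}$. The second variation formula gives
\[
	\int_0^L\eta^2\Ric(\gamma',\gamma')\,\dd t\leq(n-1)\int_0^L(\eta')^2\,\dd t=2(n-1),
\]
and therefore
\[
	\int_0^Lw\,\dd t=\int_0^L\eta^2w\,\dd t+\int_0^L(1-\eta^2)w\,\dd t\leq\frac{2(n-1)}{\lambda}+2(1+\sqrt q).
\]
This proves \eqref{eq_geodesic}.

(i) The integrand in \eqref{eq_geodesic} is the derivative of $\inner{X}{\gamma'}$, and $|X|=r$.

(ii) We may assume that $x\neq y$. The function $\delta(s)=d(\phi_s(x),\phi_s(y))$ is positive and locally Lipschitz. Suppose that it is differentiable at $s_0$, and let $\gamma$ be a minimizing geodesic from $\phi_{s_0}(x)$ to $\phi_{s_0}(y)$. The length of $\phi_{s-s_0}\circ\gamma$ is at least $\delta(s)$, with equality at $s_0$, so the two functions have the same derivative at $s_0$. The derivative of the length is the left-hand side of \eqref{eq_geodesic}. Hence $\delta'\geq\delta-D$ almost everywhere, and (ii) follows by integration.
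\end{proof}

Fix a connected component $\Sigma$ of $\{r=1\}$. It is a closed hypersurface, by Lemma \ref{lem_distance}(i). The map $(s,x)\mapsto\phi_s(x)$ is a diffeomorphism from $\R\times\Sigma$ onto a component $M_\Sigma$ of $M\setminus N$, and every component of $M\setminus N$ arises in this way. We identify $M_\Sigma$ with $\R\times\Sigma$, so that
\[
	r=e^s,\qquad X=\partial_s,\qquad g=r^2(\dd s^2+h_s),
\]
where $h=h_s$ is a smooth family of metrics on $\Sigma$. We write $\Sigma_r=\{\log r\}\times\Sigma$, and a dot stands for $\partial_s$. Since $PX=X$, the endomorphism $P$ preserves $T\Sigma_r$. We set
\[
	U=P|_{T\Sigma_r},\qquad Q=\Id-U,
\]
and regard $U$ and $Q$ as $h_s$-self-adjoint endomorphisms of $T\Sigma$ depending on $s$. The shape operator $S=\nabla^2r$ of $\Sigma_r$ equals $U/r$.

\begin{lemma}\label{lem_level}
For every $s\in\R$ and all $Y,Z\in T\Sigma$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
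\item $\trg U=q-1$ and $|U|^2+T(X,X)=q-1$;
\item $\dot h(Y,Z)=-2h(QY,Z)$; the normalized volume measure $\sigma$ of $h_s$ does not depend on $s$, and $|\Sigma_r|=r^{q-1}|\Sigma|$;
\item $(\divg_hU)(Y)=T(X,Y)$;
\item $\dot U$ is the restriction of $\nabla_XP$ to $T\Sigma_r$, and
\begin{align}\label{eq_Qdot}
	h(\dot QY,Z)=\lambda r^2h(QY,Z)+(q-2)h(UY,Z)-\Ric_h(Y,Z)+T(Y,Z).
\end{align}
\end{enumerate}
These identities follow from \eqref{eq_iso} alone, without using the sign of $T$.
\end{lemma}

\begin{proof}
(i) This is \eqref{eq_P}, since $P\nabla r=\nabla r$.

(ii) Restricting $\mathcal L_Xg=2g(P\cdot,\cdot)$ to $T\Sigma_r$, we get $\partial_s(r^2h)=2r^2h(U\cdot,\cdot)$, which is the first assertion. The logarithmic derivative of the volume measure of $h_s$ is thus the constant $-\trg Q=q-n$, and that of the volume measure of $r^2h_s$ is $q-1$.

(iii) The contracted Codazzi equation of $\Sigma_r$ is $\divg S-\dd(\trg S)=\Ric(\nabla r,\cdot)$. Here $\trg S=(q-1)/r$ is constant on $\Sigma_r$. Multiply by $r$, and note that the divergence of an endomorphism, viewed as a one-form, is unchanged when the metric is multiplied by a constant.

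(iv) As $\nabla X=P$ commutes with $P$, we have $\mathcal L_XP=\nabla_XP$, which gives the first assertion. In particular, $\nabla_{\nabla r}S=(\dot U-U)/r^2$. The Gauss and Riccati equations give
\[
	\Ric_{\Sigma_r}(Y,Z)=\Ric(Y,Z)+g\big((\nabla_{\nabla r}S+(\trg S)S)Y,Z\big).
\]
As bilinear forms on $T\Sigma_r$, we have $\Ric_{\Sigma_r}=\Ric_h$, $g=r^2h$ and $\Ric=\lambda g(Q\cdot,\cdot)+T$. Therefore
\[
	\Ric_h(Y,Z)=\lambda r^2h(QY,Z)+T(Y,Z)+h\big((\dot U+(q-2)U)Y,Z\big),
\]
and \eqref{eq_Qdot} follows from $\dot U=-\dot Q$.
\end{proof}

\section{The first eigenvalue of the level sets}\label{sec_eigenvalue}

From now on, norms, gradients, divergences, Hessians and Laplacians on $\Sigma$ are those of $h_s$. Integrals over $\Sigma$ are taken with respect to the fixed probability measure $\sigma$. As $\sigma$ is a constant multiple of the volume measure of $h_s$, we may integrate by parts as usual. The first positive eigenvalue of $-\Delta$ on $(\Sigma,h_s)$ is
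\begin{align}\label{eq_nu}
	\nu(s)=\min\Big\{\int_\Sigma|\nabla\varphi|^2\dsig:\ \varphi\in H^1(\Sigma),\ \int_\Sigma\varphi\dsig=0,\ \int_\Sigma\varphi^2\dsig=1\Big\},
\end{align}
and the class of competitors does not depend on $s$. In terms of the induced metric, $\nu(s)$ is $r^2$ times the first positive eigenvalue of $\Sigma_r$.

\begin{proposition}\label{prop_bounded}
The function $\nu(s)$ stays bounded as $s\to\infty$.
\end{proposition}

\begin{proof}
We first show that some level set $\Sigma_r$ contains two points whose distance in $M$ exceeds $D$. Suppose not. For $\rho>0$, every point of the shell $M_\Sigma\cap\{\rho\leq r\leq\rho+1\}$ is within distance one of $\Sigma_\rho$, so the shell is contained in a closed ball of radius $D+1$. By \eqref{eq_bounds} and the Bishop comparison theorem, its volume is bounded independently of $\rho$. On the other hand, by Lemma \ref{lem_level}(ii), this volume is $|\Sigma|\int_\rho^{\rho+1}r^{q-1}\,\dd r$, which is unbounded since $q\geq2$.

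By continuity, there are therefore $s_0\in\R$, $c>0$ and nonempty open sets $\Omega_1,\Omega_2\subset\Sigma$ such that
\[
	d(\phi_{s_0}(x),\phi_{s_0}(y))\geq D+ce^{s_0}\qquad\text{for all }x\in\Omega_1,\ y\in\Omega_2.
\]
Let $s\geq s_0$. Lemma \ref{lem_distance}(ii) gives $d(\phi_s(x),\phi_s(y))\geq ce^s$ for the same $x$ and $y$. Distances within $\Sigma_r$ are no smaller than distances in $M$, so the $h_s$-distance from $\Omega_1$ to $\Omega_2$ is at least $c$. The function $u=\min\{1,c^{-1}d_{h_s}(\cdot,\Omega_1)\}$ is then $c^{-1}$-Lipschitz for $h_s$, and it equals $0$ on $\Omega_1$ and $1$ on $\Omega_2$. Its variance is
\[
	\frac12\int_\Sigma\int_\Sigma\big(u(x)-u(y)\big)^2\dsig(x)\dsig(y)\geq\sigma(\Omega_1)\sigma(\Omega_2).
\]
By \eqref{eq_nu}, $\nu(s)\leq\big(c^2\sigma(\Omega_1)\sigma(\Omega_2)\big)^{-1}$ for every $s\geq s_0$.
\end{proof}

\section{A Bochner identity on the level sets}\label{sec_bochner}

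In this section, $\varphi$ is a smooth function on $\Sigma$ which does not depend on $s$. Its gradient $V=\nabla\varphi$ does depend on $s$, and so do
\[
	E(s)=\int_\Sigma|V|^2\dsig,\qquad B(s)=\int_\Sigma(\Delta\varphi)^2\dsig.
\]
By Lemma \ref{lem_level}(ii),
\begin{align}\label{eq_first}
	\dot V=2QV,\qquad \dot E=2\int_\Sigma\inner{QV}{V}\dsig,\qquad \dot B=4\int_\Sigma\Delta\varphi\,\divg(QV)\dsig.
\end{align}
For the last formula, note that $\Delta\varphi=\divg V$, and that the divergence of a vector field depends only on the measure $\sigma$. We also set
\[
	a=\frac{\divg(UV)}{q-1},\qquad \mathcal D=|\nabla^2\varphi-aU|^2+T(V-aX,V-aX).
\]
Both terms of $\mathcal D$ are nonnegative.

\begin{theorem}\label{thm_identity}
For every $q\geq2$ and every $\varphi\in C^\infty(\Sigma)$,
\begin{align}\label{eq_identity}
\begin{split}
	\frac{\dd}{\dd s}\Big(\dot E+(q-2)E+\frac{B}{q-1}\Big)={}&\lambda r^2\dot E-\frac{2(q-2)}{q-1}\big(B-(q-1)E\big)\\
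	&+\int_\Sigma\Big(4|QV|^2+\frac{2}{q-1}\big(\divg(QV)\big)^2+2\mathcal D\Big)\dsig.
\end{split}
\end{align}
\end{theorem}

\begin{proof}
Write $\inner{QV}{V}=\dd\varphi(QV)$ and differentiate the second formula in \eqref{eq_first}. This gives
\[
	\ddot E=\int_\Sigma\big(2\inner{\dot QV}{V}+4|QV|^2\big)\dsig.
\]
We insert \eqref{eq_Qdot}, the equality $2\int_\Sigma\inner{UV}{V}\dsig=2E-\dot E$, and the integrated Bochner formula
\[
	\int_\Sigma\Ric_h(V,V)\dsig=B-\int_\Sigma|\nabla^2\varphi|^2\dsig.
\]
The result is
\begin{align}\label{eq_second}
	\ddot E=\lambda r^2\dot E+(q-2)(2E-\dot E)-2B+\int_\Sigma\big(4|QV|^2+2|\nabla^2\varphi|^2+2T(V,V)\big)\dsig.
\end{align}
By Lemma \ref{lem_level}(iii), $(q-1)a=\inner{U}{\nabla^2\varphi}+T(X,V)$. Expanding $\mathcal D$ and using Lemma \ref{lem_level}(i), we find
\begin{align*}
	\mathcal D&=|\nabla^2\varphi|^2+T(V,V)-2a\big(\inner{U}{\nabla^2\varphi}+T(X,V)\big)+a^2\big(|U|^2+T(X,X)\big)\\
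	&=|\nabla^2\varphi|^2+T(V,V)-(q-1)a^2.
\end{align*}
Moreover, $(q-1)a=\Delta\varphi-\divg(QV)$, so that, by the third formula in \eqref{eq_first},
\[
	2(q-1)^2\int_\Sigma a^2\dsig=2B-\dot B+2\int_\Sigma\big(\divg(QV)\big)^2\dsig.
\]
These two equalities give
\[
	2\int_\Sigma\big(|\nabla^2\varphi|^2+T(V,V)\big)\dsig=\frac{2B-\dot B}{q-1}+\int_\Sigma\Big(\frac{2}{q-1}\big(\divg(QV)\big)^2+2\mathcal D\Big)\dsig,
\]
and substitution in \eqref{eq_second} yields \eqref{eq_identity}.
\end{proof}

When $q=2$, the identity becomes a monotonicity formula.

\begin{corollary}\label{cor_monotone}
Suppose that $q=2$. Then $Q\geq0$. If $\int_\Sigma\varphi^2\dsig=1$, the function $F=\dot E+B-E^2$ satisfies
\begin{align}\label{eq_monotone}
	0\leq\dot E\leq F,\qquad 0\leq B-E^2\leq F,\qquad \dot F\geq(\lambda r^2-2E)\dot E.
\end{align}
\end{corollary}

\begin{proof}
By Lemma \ref{lem_level}(i), $|U|\leq1$, so every eigenvalue of $U$ is at most one. Hence $Q\geq0$, and $\dot E\geq0$ by \eqref{eq_first}. Since $E=-\int_\Sigma\varphi\Delta\varphi\dsig$,
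\begin{align}\label{eq_variance}
	B-E^2=\int_\Sigma(\Delta\varphi+E\varphi)^2\dsig\geq0.
\end{align}
Finally, \eqref{eq_identity} with $q=2$ gives $\ddot E+\dot B\geq\lambda r^2\dot E$.
\end{proof}

\section{Focal sets of codimension two}\label{sec_two}

We keep the notation of the previous sections and assume now that $q=2$. The main step is to produce a single function which is an eigenfunction on every level set.

\begin{proposition}\label{prop_eigenfunction}
There are a nonconstant function $\varphi\in C^\infty(\Sigma)$ and a constant $\mu>0$ such that, for every $s\in\R$,
\begin{align}\label{eq_obata}
	U\nabla\varphi=\nabla\varphi,\qquad \nabla^2\varphi=-\mu\varphi\,U.
\end{align}
\end{proposition}

\begin{proof}
By Corollary \ref{cor_monotone}, the energy of each fixed function is nondecreasing in $s$, and by \eqref{eq_nu} so is $\nu$. By Proposition \ref{prop_bounded}, $\nu$ has a finite limit $\nu_\infty$ as $s\to\infty$. Therefore $\nu$ is differentiable almost everywhere and $\int_0^\infty\dot\nu\,\dd s<\infty$. We can thus choose points of differentiability $s_j\to\infty$ such that
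\[
	\varepsilon_j=\dot\nu(s_j)\longrightarrow0.
\]
Let $\varphi_j$ be an eigenfunction of $h_{s_j}$ for the eigenvalue $\nu(s_j)$, with $\int_\Sigma\varphi_j^2\dsig=1$. Let $E_j$, $B_j$ and $F_j$ be the functions of $s$ attached to $\varphi_j$ in Section \ref{sec_bochner}. By \eqref{eq_nu}, $E_j\geq\nu$ on $\R$, with equality at $s_j$, whence $\dot E_j(s_j)=\varepsilon_j$. Also $B_j(s_j)=E_j(s_j)^2$. Consequently,
\[
	F_j(s_j)=\varepsilon_j,\qquad E_j(s)\leq E_j(s_j)\leq\nu_\infty\quad\text{for }s\leq s_j.
\]

Define
\[
	\omega(s)=\max\{2\nu_\infty-\lambda e^{2s},0\},\qquad W(s)=\int_s^\infty\omega(t)\,\dd t.
\]
Since $\omega$ vanishes for large $s$, the function $W$ is finite. For $s\leq s_j$, \eqref{eq_monotone} gives $\dot F_j\geq-\omega\dot E_j\geq-\omega F_j$, so that $e^{-W}F_j$ is nondecreasing on $(-\infty,s_j]$. Hence
\begin{align}\label{eq_small}
	0\leq F_j(s)\leq e^{W(s)}\varepsilon_j\qquad\text{for }s\leq s_j.
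\end{align}
By \eqref{eq_monotone} and \eqref{eq_small}, for every fixed $s\in\R$,
\begin{align}\label{eq_limits}
	\dot E_j(s)\longrightarrow0,\qquad B_j(s)-E_j(s)^2\longrightarrow0.
\end{align}

In particular, $B_j(0)$ is bounded. By the elliptic estimate for the fixed metric $h_0$, the sequence $\varphi_j$ is bounded in $H^2(\Sigma)$. After passing to a subsequence, it converges weakly in $H^2(\Sigma)$ and strongly in $H^1(\Sigma)$ to a function $\varphi$ with $\int_\Sigma\varphi\dsig=0$ and $\int_\Sigma\varphi^2\dsig=1$. Let $E$ be the energy of $\varphi$. The formula for $\dot E$ in \eqref{eq_first} holds for $H^1$ functions, so $E_j(s)\to E(s)$ and $\dot E_j(s)\to\dot E(s)$ for every $s$. By \eqref{eq_limits}, $E$ is equal to a constant $\mu$, which is positive because $\varphi$ is not constant and $\Sigma$ is connected. For each $s$, the functions $\Delta\varphi_j+E_j(s)\varphi_j$ converge weakly in $L^2$ to $\Delta\varphi+\mu\varphi$, and their norms tend to zero by \eqref{eq_variance} and \eqref{eq_limits}. Thus
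\[
	\Delta\varphi=-\mu\varphi\qquad\text{on }(\Sigma,h_s)\text{ for every }s\in\R,
\]
and $\varphi$ is smooth.

We now apply Theorem \ref{thm_identity} to $\varphi$. Since $q=2$ and both $E=\mu$ and $B=\mu^2$ are constant, the integral in \eqref{eq_identity} vanishes. Hence $QV=0$ and $\nabla^2\varphi=aU$, where $a=\divg(UV)=\Delta\varphi=-\mu\varphi$. This is \eqref{eq_obata}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_split}]
Let $\varphi$ be as in Proposition \ref{prop_eigenfunction}, let $V=\nabla\varphi$, and let $\Omega=\{\dd\varphi\neq0\}\subset\Sigma$. By \eqref{eq_obata}, the function $|V|^2+\mu\varphi^2$ has zero differential on $\Sigma$, so it is a positive constant. If $\dd\varphi$ vanished on a nonempty open set, then $\varphi=-\Delta\varphi/\mu$ would vanish there too, which is impossible. Thus $\Omega$ is dense in $\Sigma$.

On $\Omega$, the unit vector field $\xi=V/|V|$ satisfies $U\xi=\xi$. Since $|U|\leq1$, all the other eigenvalues of $U$ are zero, that is,
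\begin{align}\label{eq_projection}
	UY=\inner{Y}{\xi}\xi=\frac{\dd\varphi(Y)}{\dd\varphi(V)}V.
\end{align}
By \eqref{eq_obata}, $\nabla_YV=-\mu\varphi\,UY$ is a multiple of $\xi$ for every $Y$, so $\xi$ is parallel for $h_s$. Moreover, $\dot V=2QV=0$, so the last expression in \eqref{eq_projection} does not depend on $s$. Since $\Omega$ is dense, we conclude that
\begin{align}\label{eq_U_parallel}
	U^2=U,\qquad \nabla^hU=0,\qquad \dot U=0\qquad\text{on }\R\times\Sigma.
\end{align}

We claim that $P$ is parallel on $M_\Sigma$. As $P\nabla r=\nabla r$ and $\nabla_X\nabla r=0$, we have $(\nabla_XP)\nabla r=0$, and $\nabla_XP$ restricts to $\dot U=0$ on $T\Sigma_r$ by Lemma \ref{lem_level}(iv). Let $Y$ be tangent to $\Sigma_r$. Then
\[
	(\nabla_YP)\nabla r=(\Id-P)\nabla_Y\nabla r=\frac1r(U-U^2)Y=0,
\]
and, for $Z$ tangent to $\Sigma_r$, the tangential part of $(\nabla_YP)Z$ is $(\nabla^h_YU)Z=0$. Since $\nabla_YP$ is self-adjoint, it vanishes, and the claim is proved.

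The component $\Sigma$ was arbitrary, and $M\setminus N$ is dense. Hence $P$ is parallel on all of $M$, and it is an orthogonal projection of rank two, by \eqref{eq_U_parallel} and \eqref{eq_P}. By the de Rham theorem, the universal cover of $M$ is a Riemannian product $\widetilde N^{n-2}\times K^2$ of complete simply connected manifolds, with $T\widetilde N=\ker P$ and $TK=\operatorname{im}P$. Since $X=PX$ is tangent to $K$, the lift of $f$ is a function on $K$, and $\nabla X=\Id$ on $K$. The curvature operator of $K$ therefore annihilates $X$, so the Gaussian curvature of $K$ vanishes on the dense set where $X\neq0$. Thus $K=\R^2$ and, by \eqref{eq_iso}, $f=\frac\lambda2|x|^2$ for a suitable choice of origin. If $n>2$, then \eqref{eq_super} gives $\Ric_{\widetilde N}\geq\lambda g_{\widetilde N}$, and $\widetilde N$ is compact by the theorem of Myers.

A deck transformation is an isometry which preserves $f$, and hence the splitting. It is therefore the product of an isometry of $\widetilde N$ and an orthogonal map of $\R^2$. The deck group acts freely and properly discontinuously on the compact set $\widetilde N\times\{0\}$, so it is finite.
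\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
After adding a constant to $f$, equations \eqref{eq_iso} hold with $q=2$, and \eqref{eq_super} holds with equality. Theorem \ref{thm_split} applies, and the restriction of \eqref{eq_soliton} to the first factor reads $\Ric_{\widetilde N}=\lambda g_{\widetilde N}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_range}]
By \cite[Theorems 1 and 10]{fr16}, $R=k\lambda$ for an integer $0\leq k\leq n$ different from one. The soliton is rigid for $k\in\{0,n\}$ by \cite[Propositions 3.1 and 3.3]{pewy}, for $k=n-1$ by \cite[Theorem 10]{fr16}, for $k\in\{2,3\}$ by \cite[Corollary 1.3]{horfocal}, and for $k=n-2$ by Theorem \ref{thm_main}. If $n\leq6$, every integer $k$ satisfies $k\leq3$ or $k\geq n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_six}]
By Corollary \ref{cor_range}, $M$ is a finite quotient of $\widetilde N^k\times\R^{6-k}$, where $R=k\lambda$, $k\neq1$, and $\widetilde N^k$ is a compact simply connected Einstein manifold with Einstein constant $\lambda$. For $k\in\{2,3\}$, such a manifold is the round sphere of radius $\sqrt{(k-1)/\lambda}$.
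\end{proof}

\section{Focal sets of higher codimension}\label{sec_higher}

The examples of Theorem \ref{thm_examples} are doubly warped products. The sphere in $\R^q$ is made smaller than in the Euclidean metric, and the other factor grows so as to keep the volume density unchanged.

\begin{proof}[Proof of Theorem \ref{thm_examples}]
Put $p=q-1\geq2$, and let $r=|x|$ on $\R^q$. On $\R^q\times\Sph^k$, define
\[
	g=\dd r^2+r^2e^{-2t/p}g_{\Sph^p}+c^2e^{2t/k}g_{\Sph^k},\qquad f=\frac\lambda2r^2,
\]
where $g_{\Sph^p}$ and $g_{\Sph^k}$ are the round metrics of radius one, and
\[
	t=\frac{\lambda r^2}{1+\lambda r^2},\qquad c^2=\frac{1}{3(p+2)\lambda}.
\]
Since $t$ is a smooth function of $r^2$ which vanishes at the origin, $g$ is smooth. Since $0\leq t<1$, it is uniformly equivalent to the standard product metric, and hence complete. The volume density in these coordinates is $c^kr^p$, so $\Delta r=p/r$, and \eqref{eq_iso} holds. With the dot denoting $r\partial_r$, as before,
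\begin{align}\label{eq_t}
	\dot t=2t(1-t),\qquad \ddot t=4t(1-t)(1-2t),\qquad \lambda r^2\dot t=2t^2.
\end{align}
The rescaled level sets are the Riemannian products
\[
	h_s=e^{-2t/p}g_{\Sph^p}+c^2r^{-2}e^{2t/k}g_{\Sph^k},
\]
and $U$ is multiplication by $1-\dot t/p$ on $T\Sph^p$ and by $\dot t/k$ on $T\Sph^k$. These eigenvalues are not constant, so $\nabla^2f$ is not parallel.

We check that $T\geq0$ for $r>0$ by means of Lemma \ref{lem_level}; the inequality then extends to $r=0$ by continuity. Since $U$ is parallel for $h_s$, we have $T(X,Y)=0$ for $Y$ tangent to the level sets. Since $0<\dot t\leq\frac12$,
\[
	T(X,X)=p-|U|^2=2\dot t-\Big(\frac1p+\frac1k\Big)\dot t^{\,2}>0.
\]
By \eqref{eq_Qdot}, the restriction of $T$ to the level sets is block diagonal. It equals $\tau_1h_s$ on $T\Sph^p$ and $\tau_2h_s$ on $T\Sph^k$, where
\begin{align*}
	\tau_1&=\frac{\ddot t-\lambda r^2\dot t}{p}+(p-1)\Big(e^{2t/p}-1+\frac{\dot t}{p}\Big),\\
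	\tau_2&=-\frac{\ddot t+(p-1)\dot t}{k}-\lambda r^2\Big(1-\frac{\dot t}{k}\Big)+\frac{(k-1)r^2}{c^2}e^{-2t/k}.
\end{align*}
From $p\geq2$, $e^{2t/p}-1\geq2t/p$ and \eqref{eq_t}, we get
\[
	p\tau_1\geq\ddot t-\lambda r^2\dot t+2t+\dot t=8t(1-t)^2\geq0.
\]
For $\tau_2$, we use $k\geq2$, $\ddot t\leq4t$, $0\leq\dot t\leq2t$, $t\leq\lambda r^2$ and $e^{-2t/k}\geq\frac13$, which give
\[
	\tau_2\geq-(p+1)t-\lambda r^2+\frac{r^2}{3c^2}\geq\Big(\frac{1}{3c^2}-(p+2)\lambda\Big)r^2=0.
\]
Thus \eqref{eq_super} holds. Finally, the eigenvalues of $P$ are at most one, so $\Ric\geq\lambda(\Id-P)\geq0$.
\end{proof}

\begin{remark}\label{rem_higher}
The assumption $q=2$ was used for two purposes in Corollary \ref{cor_monotone}: it implies that $Q\geq0$, and it removes the term $B-(q-1)E$ from \eqref{eq_identity}. In the examples above $Q\geq0$ still holds, so it is the second point that is essential. The level sets there converge, after rescaling, to the round sphere of radius $e^{-1/p}<1$. The cone over this sphere is not flat when $p\geq2$, whereas the cone over a circle is flat away from its vertex, whatever the length of the circle. Since $T(X,X)>0$ for $r>0$, these examples do not satisfy \eqref{eq_soliton}, and they leave the conjecture of Cao undecided for $q\geq3$ and $k\geq4$.
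\end{remark}

\begin{thebibliography}{99}

\bibitem{chengzhou}
X. Cheng and D. Zhou, \emph{Rigidity of four-dimensional gradient shrinking Ricci solitons}, J. Reine Angew. Math. \textbf{802} (2023), 255--274.

\bibitem{fr16}
M. Fern\'andez-L\'opez and E. Garc\'ia-R\'io, \emph{On gradient Ricci solitons with constant scalar curvature}, Proc. Amer. Math. Soc. \textbf{144} (2016), 369--378.

\bibitem{hamilton}
R. S. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry, Vol. II, International Press, 1995, 7--136.

\bibitem{horkahler}
M. A. R. M. Hor\'acio, \emph{Rigidity of nonsteady gradient K\"ahler--Ricci solitons with constant scalar curvature}, preprint, arXiv:2609.29359.

\bibitem{horfocal}
M. A. R. M. Hor\'acio, \emph{Rigidity of shrinking Ricci solitons with low-dimensional focal sets}, preprint, arXiv:2611.02740.

\bibitem{hlowz}
M. Hor\'acio, W. Li, J. Ou, G. Wu and D. Zhou, \emph{Rigidity of K\"ahler--Ricci solitons with constant scalar curvature}, preprint, arXiv:2610.11935.

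\bibitem{lloqwz}
F. Li, W. Li, J. Ou, Y. Qu, G. Wu and D. Zhou, \emph{Rigidity of constant-scalar-curvature Ricci shrinkers with totally geodesic focal set}, preprint, arXiv:2610.37151.

\bibitem{loqw}
F. Li, J. Ou, Y. Qu and G. Wu, \emph{Rigidity of five-dimensional shrinking gradient Ricci solitons}, preprint.

\bibitem{lqw}
F. Li, Y. Qu and G. Wu, \emph{Rigidity of shrinking gradient Ricci soliton with constant scalar curvature}, preprint, arXiv:2608.20040.

\bibitem{lowz}
W. Li, J. Ou, G. Wu and D. Zhou, \emph{K\"ahler--Ricci shrinkers with constant scalar curvature are rigid}, preprint, arXiv:2609.36418.

\bibitem{obata}
M. Obata, \emph{Certain conditions for a Riemannian manifold to be isometric with a sphere}, J. Math. Soc. Japan \textbf{14} (1962), 333--340.

\bibitem{perelman}
G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, preprint, arXiv:math/0211159.

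\bibitem{pewy}
P. Petersen and W. Wylie, \emph{Rigidity of gradient Ricci solitons}, Pacific J. Math. \textbf{241} (2009), 329--345.

\bibitem{wangwu}
C. Wang and G. Wu, \emph{A note on rigidity of shrinking gradient Ricci solitons with constant scalar curvature}, preprint, arXiv:2604.23939.

\end{thebibliography}

\end{document}
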